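# Strong colourings of sparse graphs using edges of small degree sum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haxell proved that every graph of maximum degree $\Delta$ has strong chromatic number at most $(\frac{11}{4}+o(1))\Delta$. We show that for $k$-degenerate graphs the right answer is $\Delta+\Theta(k)$, so that $\Delta+O(1)$ colours suffice for planar graphs. We also show that $(1+o(1))t$ colours suffice whenever every subgraph with an edge has an edge of degree sum at most $t$. If $t+1$ is prime then $t$ colours suffice, which is best possible. The proof rests on a trace computation for the graph polynomial in characteristic $p$.

## 1 Introduction and motivation

Given a graph $G$ with its vertices partitioned, an *independent transversal* is a stable set with one vertex in each part. A natural question is when the whole graph splits into such sets. We call $G$ *strongly $m$-colourable* if, for every partition of $V(G)$ into parts of size at most $m$, some proper $m$-colouring of $G$ repeats no colour within a part. The *strong chromatic number* $s\chi(G)$ is the least such $m$. It was introduced by Alon [3] and Fellows [11], and the central problem about it is the following (see [2]).

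**Conjecture 1.** *Every graph of maximum degree $\Delta\ge1$ satisfies $s\chi(G)\le 2\Delta$.*

The obstruction behind this bound is a complete bipartite graph. If $G$ contains $K_{a,b}$ and $m<a+b$, we can take two parts inside its two sides with $m+1$ vertices in total, and these vertices need distinct colours. Hence $s\chi(G)\ge a+b$. In particular $s\chi(G)\ge\Delta+1$ always holds.

Aharoni, Berger and Ziv [2] proved the fractional form of Conjecture 1. Lo and Sanhueza-Matamala [17] proved it asymptotically when $\Delta$ is linear in the number of vertices. The best general bounds are due to Haxell [14, 15]:

**Theorem 2 (Haxell).** *Every graph of maximum degree $\Delta\ge1$ satisfies $s\chi(G)\le 3\Delta-1$ and $s\chi(G)\le(\frac{11}{4}+o(1))\Delta$.*

A sparse graph contains only very unbalanced complete bipartite graphs, so one expects it to need far fewer colours. For example, Aharoni, Berger and Joó [1] conjectured that in a planar graph, parts of size $\Delta+2$ force one independent transversal. We show that parts of a suitable size $\Delta+O(1)$ force a partition into them:

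**Theorem 3.** *There is a constant $\Delta_0$ such that for all $k\ge1$ and $\Delta\ge\Delta_0$, every $k$-degenerate graph of maximum degree $\Delta$ satisfies $s\chi(G)\le\Delta+20k$.*

With Theorem 2 this gives $s\chi(G)\le\Delta+O(k)$ for all $\Delta$. Since $K_{k,\Delta}$ needs $\Delta+k$ colours, only the constant can be improved.

Our second result has the right constant. Let $\theta^*(G)$ be the least $t\ge 0$ such that every subgraph $H$ of $G$ with an edge has an edge $uv$ with $d_H(u)+d_H(v)\le t$. Thus $\theta^*(G)$ is at most the *Ore-degree* $\max_{uv\in E(G)}(d(u)+d(v))$, which is at most $2\Delta$. If $G$ is $k$-degenerate, then every such $H$ has a non-isolated vertex of degree at most $k$, so
$$\theta^*(G)\le\Delta(G)+k. \tag{1}$$

**Theorem 4.** *If $t\ge1$ and $\theta^*(G)\le t$, then $s\chi(G)\le t+O(t^{0.525})$.*

Every $K_{a,b}$ with $a+b=t$ shows that this is asymptotically tight. The closest earlier result is due to Zhang [19]. He proved that for large $m$, Ore-degree at most $(2-\varepsilon)m$ suffices for stable parts of size $m$, provided that each vertex has $o(m)$ neighbours in any one part. Theorem 4 determines the threshold when the partition is unrestricted.

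Both theorems follow from an exact result:

**Theorem 5.** *Let $p$ be a prime. If $\theta^*(G)\le p-1$, then $G$ is strongly $(p-1)$-colourable.*

For instance, a forest has $s\chi=\Delta+1$ whenever $\Delta+2$ is prime. A planar graph of minimum degree at least three has an edge of degree sum at most $13$ [9]. So planar graphs have $s\chi\le\Delta+2$ whenever $\Delta\ge11$ and $\Delta+3$ is prime, and $K_{2,\Delta}$ attains this. Conjecture 1 follows when $2\Delta+1$ is prime. We do not prove Conjecture 1 for every $\Delta$, nor the exact bound $\Delta+k$ for every $\Delta$ and $k$.

## 2 Splitting the parts in three

Adding isolated vertices changes none of our hypotheses. When proving that a graph is strongly $m$-colourable, we may therefore assume that every part has exactly $m$ vertices.

Besides Theorem 5 we need three results. The first two concern primes. They are due to Baker, Harman and Pintz [6] and to Matomäki, Maynard and Shao [18], respectively.

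**Lemma 6.** *For all sufficiently large $x$, the interval $[x-x^{0.525},x]$ contains a prime.*

**Lemma 7.** *Fix $\gamma>11/20$. Every sufficiently large odd integer $N$ is a sum of three primes, each within $N^{\gamma}$ of $N/3$.*

The third divides the parts exactly while dividing other sets almost evenly. Splitting the parts to reduce a strong colouring problem goes back to Alon [3]. The rounding argument is that of Beck and Fiala [7], with exact constraints added as in Király, Lau and Singh [16].

**Lemma 8.** *Let a finite set $V$ be partitioned into parts of size $m$, and let $0\le a\le m$ be an integer. Let $\mathcal F$ be a family of subsets of $V$ such that each element lies in at most $k$ members, where $k\ge1$. Then some $T\subseteq V$ has exactly $a$ elements in each part and satisfies*
$$\Bigl|\,|T\cap F|-\tfrac am|F|\,\Bigr|\le 2k\qquad\text{for all }F\in\mathcal F.$$

*Proof.* Start with $x_v=a/m$ for all $v$. Call $v$ *floating* if $0<x_v<1$, and call $F\in\mathcal F$ *heavy* if it has more than $2k$ floating elements. We change $x$ while keeping its sum on each part equal to $a$.

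Suppose there are $N>0$ floating elements. Fewer than $N/2$ sets are heavy. A part with a floating element has at least two, because its sum is an integer, so there are at most $N/2$ such parts. Hence some nonzero vector supported on the floating elements sums to zero on every part and on every heavy set. Move $x$ along this vector until another coordinate reaches $0$ or $1$.

Repeating this step, we reach the indicator vector of a set $T$. The sum of $x$ on $F$ is constant while $F$ is heavy, and changes by at most $2k$ afterwards. ∎

*Proof of Theorem 3.* Let $m$ be the even number in $\{\Delta+19k,\ \Delta+19k+1\}$, and partition $V(G)$ into parts of size $m$. If $\Delta_0$ is large, Lemma 7 gives primes with $p_1+p_2+p_3=m+3$ such that each $m_j=p_j-1$ is at least $\frac6{19}m$. Note that $m_1+m_2+m_3=m$.

Order the vertices so that each has at most $k$ earlier neighbours, and let $L(v)$ be the set of later neighbours of $v$. Each vertex lies in at most $k$ of the sets $L(v)$. Apply Lemma 8 to these sets with $a=m_1$, obtaining $T_1$. Apply it again on $V(G)\setminus T_1$ with $a=m_2$, obtaining $T_2$, and let $T_3$ be the rest. The estimate in Lemma 8 also holds for the complement of $T$, with $m-a$ in place of $a$. So $T_j$ has exactly $m_j$ vertices in each part, and
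$$|L(v)\cap T_j|\le \tfrac{m_j}{m}\Delta+4k\qquad\text{for every vertex } v.$$

Thus $G[T_j]$ is $k$-degenerate with maximum degree at most $\frac{m_j}{m}\Delta+5k$. By (1),
$$\theta^*(G[T_j])\le \tfrac{m_j}{m}\Delta+6k\le\tfrac{m_j}{m}(\Delta+19k)\le m_j=p_j-1.$$
By Theorem 5, $G[T_j]$ has a proper $m_j$-colouring that repeats no colour within a part. Using disjoint palettes for $j=1,2,3$ gives the required colouring of $G$ with $m\le\Delta+20k$ colours. ∎

*Proof of Theorem 4.* Let $p$ be the least prime greater than $t$. Theorem 5 gives $s\chi(G)\le p-1$. For large $t$, Lemma 6 gives $p\le t+2t^{0.525}$. ∎

The next section supplies the proof of Theorem 5.

## 3 Strong colourings with $p-1$ colours

We use the polynomial method of Alon and Tarsi [5], which Fleischner and Stiebitz [12] used to colour the union of a cycle and disjoint triangles. Glynn [13] showed that computing modulo $p$ is effective for Latin squares of order $p-1$. Our way of detecting a direct summand by a trace comes from modular representation theory; see Benson and Carlson [8].

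Fix a prime $p$. Unless we say otherwise, all spaces are over $\mathbb F_p$. Let $P_a$ be the space of polynomials of degree at most $a$ in one variable. For a vector $d$ of nonnegative integers indexed by $V$, let $P_d=\bigotimes_{v\in V}P_{d(v)}$ be the space of polynomials of degree at most $d(v)$ in each variable $x_v$. On any such space, $\partial$ denotes the sum of the partial derivatives in all the variables. The *graph polynomial* of $G$ is
$$f_G=\prod_{uv\in E(G)}(x_u-x_v),$$
with the edges oriented arbitrarily. It lies in $P_{d_G}$, where $d_G$ is the vector of degrees, and it satisfies $\partial f_G=0$.

We need the classical polarization map. Let $a,b\ge0$ with $a+b\le p-1$. Define $\mu:P_a\otimes P_b\to P_{a+b}$ by $h(x,y)\mapsto h(x,x)$, and define $\pi:P_{a+b}\to P_a\otimes P_b$ by
$$\pi(x^n)=\binom{a+b}{n}^{-1}\sum_{i+j=n}\binom ai\binom bj x^iy^j .$$
The denominator is nonzero because $a+b<p$. By Vandermonde's identity, $\mu\pi$ is the identity map. Both maps preserve total degree, and both commute with $\partial$. For $\mu$ this is the chain rule. For $\pi$, if $i+j=n-1$ then the coefficient of $x^iy^j$ in $\partial\pi(x^n)$ is
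$$\binom{a+b}{n}^{-1}\binom ai\binom bj\bigl((a-i)+(b-j)\bigr)=n\binom{a+b}{n-1}^{-1}\binom ai\binom bj ,$$
which is its coefficient in $\pi(nx^{n-1})$.

Our first lemma is where the edges of small degree sum are used.

**Lemma 9.** *If $\theta^*(G)\le p-1$, then $f_G\notin\partial P_{d_G}$.*

*Proof.* We use induction on the number of edges. If there are none, then $f_G=1$ and $\partial P_{d_G}=0$.

Otherwise choose an edge $uv$ with $d(u)+d(v)\le p-1$, and let $G'=G-uv$. Let $\mu$ and $\pi$ act on the variables $x_u,x_v$, with $a=d(u)$ and $b=d(v)$. For $h\in P_{d_G}$, the polynomial $h-\pi\mu h$ vanishes when $x_u=x_v$. So
$$\sigma(h)=\frac{h-\pi\mu h}{x_u-x_v}$$
defines a linear map $\sigma:P_{d_G}\to P_{d_{G'}}$. It commutes with $\partial$, since $\partial(x_u-x_v)=0$. Also $\sigma(f_G)=\pm f_{G'}$, since $\mu f_G=0$. If $f_G=\partial h$ with $h\in P_{d_G}$, then $f_{G'}=\pm\partial\sigma(h)$, contrary to the induction hypothesis. ∎

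For a finite set $V$, let $W_V$ be the space of polynomials of degree at most $p-2$ in each $x_v$, $v\in V$. We next turn Lemma 9 into a statement about a trace.

**Lemma 10.** *Let $G$ have vertex set $V$, with $\theta^*(G)\le p-1$. There is a linear map $\Phi:W_V\to W_V$ that commutes with $\partial$, has nonzero trace, and takes only multiples of $f_G$ as values.*

*Proof.* Write $d=d_G$. Considering the star at a vertex shows that $d(v)\le p-2$, so we may put $e(v)=p-2-d(v)$. Let $\mu_v$ and $\pi_v$ be the maps above for $(a,b)=(d(v),e(v))$. Their tensor products over $v\in V$ are the multiplication map $M:P_d\otimes P_e\to W_V$ and a map $\Pi:W_V\to P_d\otimes P_e$.

By Lemma 9 there is a linear functional $\lambda$ on $P_d$ with $\lambda\partial=0$ and $\lambda(f_G)=1$. Define $A:P_d\to P_d$ by $A(h)=\lambda(h)f_G$. Then $A\partial=\partial A=0$ and $\operatorname{tr}A=1$. Set
$$\Phi=M\,(A\otimes1)\,\Pi .$$
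This map commutes with $\partial$, and its values are multiples of $f_G$.

To find its trace, let $S_v:P_{d(v)}\to P_{d(v)}$ be the partial trace of $\pi_v\mu_v$ over the factor $P_{e(v)}$. Then
$$\operatorname{tr}\Phi=\operatorname{tr}\bigl((A\otimes1)\,\Pi M\bigr)=\operatorname{tr}\Bigl(A\cdot\bigotimes_{v}S_v\Bigr).$$
We claim that each $S_v$ is a nonzero scalar.

1. Since $\pi_v\mu_v$ preserves total degree, $S_v(x^i)=s_ix^i$ for some scalars $s_i$.
2. The map $\pi_v\mu_v$ commutes with $\partial_x\otimes1+1\otimes\partial_y$, and any commutator with $1\otimes\partial_y$ has partial trace zero. So $S_v$ commutes with $\partial_x$. This gives $is_i=is_{i-1}$ for $1\le i\le d(v)$, and hence all the $s_i$ have a common value $c_v$.
3. Finally, $(d(v)+1)c_v=\operatorname{tr}(\pi_v\mu_v)=\operatorname{tr}(\mu_v\pi_v)=p-1$, so $c_v\ne0$.

Therefore $\operatorname{tr}\Phi=\prod_vc_v\neq0$. ∎

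Since $\partial^p=0$, each of our spaces is a module over $R=\mathbb F_p[z]/(z^p)$, with $z$ acting as $\partial$. Call a Jordan block of $\partial$ *short* if its size is less than $p$. A module is free exactly when it has no short block.

**Lemma 11.** *For every finite set $V$, the operator $\partial$ has exactly one short block on $W_V$.*

*Proof.* This is clear for $V=\emptyset$. Assume it holds for $N=W_V$, and add a new variable $x$.

Let $X=P_{p-1}\otimes N$. If $\sum_i x^ih_i\in X$ is killed by $\partial$, then $(i+1)h_{i+1}=-\partial h_i$ for $0\le i\le p-2$, so it is determined by $h_0$. Thus $X$ has at most $\dim N$ blocks. As $\dim X=p\dim N$, the module $X$ is free.

Taking the coefficient of $x^{p-1}$ is a surjective module map $X\to N$ with kernel $K=P_{p-2}\otimes N$. By the Smith normal form, $X$ has an $R$-basis $(b_i)$ such that $K=\bigoplus_i z^{a_i}Rb_i$, where $0\le a_i\le p$. The blocks of $N$ have sizes $a_i$ and those of $K$ have sizes $p-a_i$, ignoring zeros. In both modules the short blocks correspond to the indices with $0<a_i<p$. So $K$ also has exactly one. ∎

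These lemmas give Theorem 5 in a stronger form, for list colouring. Theorem 5 is the case in which all lists are equal.

**Theorem 12.** *Let $p$ be a prime, let $\theta^*(G)\le p-1$, and partition $V(G)$ into parts of size at most $p-1$. Given a list of $p-1$ colours at each vertex, there is a proper colouring of $G$ from the lists that repeats no colour within a part.*

*Proof.* We may assume that the parts $V_1,\dots,V_r$ have size exactly $p-1$. Write $W=W_{V(G)}$, and let $D$ be the graph polynomial of the union of the complete graphs on the parts. Then $D\in W$ and $\partial D=0$. For $h\in W$, let $\Lambda(h)$ be the coefficient of $\prod_vx_v^{p-2}$ in $hD$.

The polynomial $D$ is a product of Vandermonde determinants. So for a monomial $x^\alpha\in W$, we have $\Lambda(x^\alpha)=\pm1$ if $\alpha$ maps each part bijectively onto $\{0,\dots,p-2\}$, and $\Lambda(x^\alpha)=0$ otherwise. Exchanging two exponents within a part changes the sign. It follows that
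$$\Lambda(D)=\pm\bigl((p-1)!\bigr)^r\ne0 .$$

Next we check that $\Lambda\partial=0$. Fix a monomial $x^\alpha\in W$ and a part $V_i$, and consider the sum of $\alpha_v\Lambda(x^\alpha/x_v)$ over $v\in V_i$ with $\alpha_v\ge1$. Suppose the term of $v$ is nonzero. Since $\alpha_v\le p-2$, exactly one other vertex $w\in V_i$ has $\alpha_w=\alpha_v$. Only $v$ and $w$ can then contribute. Their terms cancel, because $x^\alpha/x_v$ and $x^\alpha/x_w$ differ by an exchange of two exponents. Summing over the parts gives $\Lambda(\partial x^\alpha)=0$.

Let $K=\ker\Lambda$. We have shown that $W=\mathbb F_pD\oplus K$ as $R$-modules. The first summand is a short block, so $K$ is free by Lemma 11. An endomorphism of the free module $K$ has the same trace on each of the $p$ quotients $\partial^iK/\partial^{i+1}K$. Its trace on $K$ is therefore zero.

Now take $\Phi$ from Lemma 10. If $\Phi(W)\subseteq K$, then $\operatorname{tr}\Phi=\operatorname{tr}(\Phi|_K)=0$, which is false. Hence $\Lambda(f_Gg)\ne0$ for some polynomial $g$. So $f_GD$ contains a monomial in which every exponent is at most $p-2$.

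The coefficient of this monomial is nonzero modulo $p$, so it is also nonzero when $f_GD$ is expanded over $\mathbb Q$. Identify the colours with distinct rational numbers. The polynomial $f_GD$ is homogeneous, and every list is longer than the corresponding exponent. By the Combinatorial Nullstellensatz [4], we can choose the $x_v$ from their lists so that $f_GD\ne0$. This is the required colouring. ∎

It is natural to ask whether $s\chi(G)\le\theta^*(G)$ for every graph with an edge. This would imply Conjecture 1, and would replace $20k$ by $k$ in Theorem 3. Our argument does not reach it, because Lemma 11 needs the number of colours to be one less than the characteristic.

The fractional version needs no primality assumption. Suppose that $\theta^*(G)\le t$ and the parts have size $t$. By Dirichlet's theorem [10], choose $q\ge1$ with $qt+1$ prime, and replace each vertex by $q$ non-adjacent copies. Any subgraph of the new graph projects to a subgraph of $G$, so the new graph has $\theta^*\le qt$. Theorem 5 now gives $qt$ independent transversals of $G$ that cover each vertex exactly $q$ times. This extends the fractional theorem of [2] from $2\Delta$ to $\theta^*$.
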